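\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Integral points in orbits]{Silverman's conjecture on integral points in orbits of rational maps}
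\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Silverman conjectured that if $\varphi\in\QQ(z)$ is affine minimal and its second iterate is not a polynomial, then the number of integers in an orbit of $\varphi$ is bounded in terms of $\deg\varphi$. We prove this assuming a special case of Vojta's conjecture, a proof of which has recently been announced. The result extends to $S$-integers in number fields of bounded degree, and to non-minimal maps, with an optimal correction term. If the bound is allowed to depend on the number of primes of bad reduction, no conjecture is needed.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

Let $\varphi\in\QQ(z)$ have degree $d\ge2$, and suppose that its second iterate $\varphi^2$ is not a polynomial. By a theorem of Silverman \cite{Silverman:Duke}, every orbit of $\varphi$ in $\PP^1(\QQ)$ contains only finitely many integers. Their number can be made arbitrarily large by rescaling the coordinate so as to clear denominators, but this inflates the resultant. Write $\Res(\varphi)$ for the resultant of a pair of binary forms representing $\varphi$ whose coefficients are integers with no common factor. One calls $\varphi$ \emph{affine minimal} if $|\Res(\varphi)|$ cannot be decreased by conjugating by a map $z\mapsto az+b$ defined over $\QQ$.

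\begin{conj}[Silverman {\cite[Conjecture 3.47]{Silverman:ADS}}]\label{conj:Silverman}
Let $d\ge2$. There is a constant $B=B(d)$ such that if $\varphi\in\QQ(z)$ is affine minimal of degree $d$ with $\varphi^2\notin\QQ[z]$, and $\alpha\in\QQ$ has infinite orbit, then the orbit of $\alpha$ contains at most $B$ integers.
\end{conj}

This is the dynamical counterpart of Lang's conjecture on integral points of minimal Weierstrass equations, which Hindry and Silverman \cite{HindrySilverman} deduced from Szpiro's conjecture. Hsia and Silverman \cite{HsiaSilverman} gave a bound depending on the ratio of the height of $\varphi$ to the canonical height $\hh_\varphi(\alpha)$, and averages were studied in \cite{GuntherHindes}. In the other direction, Bruin and Molnar \cite{BruinMolnar} found minimal cubic maps with ten integers in an orbit; see \cite{Shaska} for a recent discussion of the cubic case.

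Our main result rests on the case of Vojta's conjecture that we call the joint $abc$-conjecture (Conjecture \ref{conj:joint}). It has a parameter $D$, which bounds the degree of the algebraic numbers involved.

\begin{thm}\label{thm:main}
Assume the joint $abc$-conjecture for $D=1$. Then Conjecture \ref{conj:Silverman} is true for every $d\ge2$.
\end{thm}

A proof of Vojta's conjecture has been announced in \cite{OpenAI}. According to \cite[\S1]{Radomskii}, the statement assumed in Theorem \ref{thm:main} has also been formalized in Lean, under the name of the joint radical inequality. We have not verified these works, and so we carry the inequality as a hypothesis. Granting them, Theorem \ref{thm:main} settles Conjecture \ref{conj:Silverman}.

We will prove a more general statement. Let $K$ be a number field and let $S$ be a finite set of places containing the archimedean ones. For $x\in K$, let $\den_S(x)$ be the contribution to the height of $x$ from the places outside $S$; it vanishes exactly when $x$ is an $S$-integer. Let $\mu_S(\varphi)\ge0$ be the amount by which the logarithmic size of the resultant of $\varphi$, away from $S$, exceeds its minimum over the $K$-conjugates of $\varphi$. Precise definitions are in \S\ref{section:background}.

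\begin{thm}\label{thm:general}
Let $d\ge2$, $D\ge1$ and $0<\epsilon\le1$, and assume the joint $abc$-conjecture for $D$. There is a $B=B(d,D,\epsilon)$ such that the following holds. Let $[K:\QQ]\le D$, let $S$ be a set of $s$ places of $K$ containing the archimedean ones, and let $\varphi\in K(z)$ have degree $d$, with $\varphi^2\notin K[z]$. Then the orbit of any $\alpha\in\PP^1(K)$ contains at most
\[4^sB+\log_d\bigl(1+\mu_S(\varphi)\bigr)\]
points $x\in K$ satisfying
\begin{equation}\label{eqn:quasi}\den_S(x)\le(1-\epsilon)\hh_\varphi(x).\end{equation}
\end{thm}

For $\epsilon=1$ this counts the $S$-integers in the orbit. The term $\log_d(1+\mu_S(\varphi))$ is best possible, as we show at the end of \S\ref{section:proof}. The same method gives an unconditional result.

\begin{thm}\label{thm:unconditional}
Let $d\ge2$, $D\ge1$ and $0<\epsilon\le1$. There is a $C=C(d,D,\epsilon)$ such that, for $K,S,\varphi,\alpha$ as in Theorem \ref{thm:general}, the orbit of $\alpha$ contains at most
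\[C^{s+t}+\log_d\bigl(1+\mu_S(\varphi)\bigr)\]
points $x\in K$ satisfying \eqref{eqn:quasi}. Here $t$ is the number of places outside $S$ at which no $K$-conjugate of $\varphi$ has good reduction.
\end{thm}

In particular, Conjecture \ref{conj:Silverman} holds unconditionally for maps whose resultant has a bounded number of prime factors. This parallels a theorem of Silverman for elliptic curves \cite{Silverman:Siegel}.

The proofs have two parts. The first deals with the fact that a minimal map can have arbitrarily large height: conjugation by $\SL_2(\ZZ)$ preserves resultants and canonical heights, so the ratio appearing in \cite{HsiaSilverman} is unbounded even for the minimal models of a single map. In \S\ref{section:coordinates} we pass to a $K$-conjugate of least height. Minimality controls this change of coordinate at the finite places. It does not control the height of the point corresponding to $\infty$, but any $s+1$ integral points of the orbit do. This reduces our theorems to a lower bound for $\hh_\varphi(\alpha)$ in terms of the least height of a $K$-conjugate of $\varphi$.

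Such a bound is a form of the Dynamical Lang Conjecture \cite[Conjecture 4.98]{Silverman:ADS}, and the second part supplies it. For polynomials, bounds of this type are due to Looper, both in terms of the number of bad places \cite{Looper:height} and uniformly under a case of Vojta's conjecture \cite{Looper:UBC}. We need arbitrary rational maps, and a height that distinguishes twists, so we give a complete proof in \S\ref{section:crossratios} and \S\ref{section:proof}. It uses the technique of \cite{Looper:UBC}, in which cross-ratios of small points are shown to be nearly units away from the bad places and are then fed into an $abc$-type inequality in many variables. In place of the analysis of polynomial Julia sets in that paper, we use a variant of a determinant of Baker \cite{Baker}, together with interpolation.

\section{Background}\label{section:background}

\subsection{Notation}
Let $K$ be a number field, $M_K$ its set of places and $M_K^0$ its set of finite places. The absolute values $|\cdot|_v$ extend the usual ones on $\QQ$, and $r_v=[K_v:\QQ_v]/[K:\QQ]$. For $v\in M_K^0$, let $\mathcal{O}_v\subseteq K_v$ be the valuation ring, let $q_v$ be the order of its residue field, and put $N_v=(\log q_v)/[K:\QQ]$. Thus $r_v\log|x|_v\in N_v\ZZ$ for $x\in K^*$. We write $h$ for the absolute logarithmic Weil height, $\log^+$ for $\max\{0,\log\}$, and
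\[\den_S(x)=\sum_{v\notin S}r_v\log^+|x|_v.\]

For $\mathbf{x}\in K_v^2$, let $\|\mathbf{x}\|_v$ be the maximum norm if $v$ is finite and the Euclidean norm otherwise. Let $\mathbf{x}\wedge\mathbf{y}$ be the determinant of two vectors. If $P,Q\in\PP^1(K)$ have lifts $\mathbf{x},\mathbf{y}\in K^2$, set
\[\delta_v(P,Q)=\frac{|\mathbf{x}\wedge\mathbf{y}|_v}{\|\mathbf{x}\|_v\|\mathbf{y}\|_v},\qquad\lambda_v(P,Q)=-\log\delta_v(P,Q).\]
The chordal distance $\delta_v$ is a metric bounded by $1$, so $\lambda_v\ge0$. For finite $v$ we have $\lambda_v(x,\infty)=\log^+|x|_v$. Since
\begin{equation}\label{eqn:normheight}h(P)\le\sum_{v\in M_K}r_v\log\|\mathbf{x}\|_v\le h(P)+\tfrac12\log2,\end{equation}
the product formula gives, for $P\ne Q$,
\begin{equation}\label{eqn:liouville}h(P)+h(Q)\le\sum_{v\in M_K}r_v\lambda_v(P,Q)\le h(P)+h(Q)+\log2.\end{equation}
The constants $c_1,\dots,c_4$ below are at least $1$ and depend only on $d$.

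\subsection{The joint $abc$-conjecture}
Let $\mathbf{z}=(z_1,\dots,z_r)$ be a tuple of algebraic numbers different from $0$ and $1$, and let $L=\QQ(z_1,\dots,z_r)$. Define
\[\rad(\mathbf{z})=\frac1{[L:\QQ]}\sum_{\mathfrak{p}}\log\#(\mathcal{O}_L/\mathfrak{p}),\qquad\Delta(\mathbf{z})=\frac{\log|\disc L|}{[L:\QQ]},\]
where $\mathfrak{p}$ runs over the primes of $L$ at which at least one of the numbers $z_j$, $1-z_j$ has nonzero valuation.

\begin{conj}[The joint $abc$-conjecture for $D$]\label{conj:joint}
For all $r\ge1$ and $\epsilon>0$ there are a nonzero $\Phi\in\QQ[T_1,\dots,T_r]$ and a constant $C_0$, depending only on $D$, $r$ and $\epsilon$, such that
\[(1-\epsilon)\sum_{j=1}^rh(z_j)\le\rad(\mathbf{z})+\Delta(\mathbf{z})+C_0\]
for all $\mathbf{z}\in(\overline{\QQ}\setminus\{0,1\})^r$ with $[\QQ(\mathbf{z}):\QQ]\le D$ and $\Phi(\mathbf{z})\ne0$.
\end{conj}

This is \cite[Conjecture 2.3]{Vojta} for the variety $(\PP^1)^r$ over $\QQ$ and the divisor on which some coordinate equals $0$, $1$ or $\infty$; the log canonical bundle is then $\mathcal{O}(1,\dots,1)$. For $D=1$ it is inequality (1.2) of \cite{Radomskii}, and for $D=r=1$ it is the $abc$-conjecture. We use it only with $\epsilon=1/2$.

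To control the discriminant term we use \cite[Theorem 2]{Silverman:disc}: if a point $P$ of projective space has field of definition $L$, of degree $\ell$ over $\QQ$, then
\begin{equation}\label{eqn:disc}\frac1\ell\log|\disc L|\le(2\ell-2)h(P)+\log\ell.\end{equation}

\subsection{Heights and resultants}
Let $\varphi\in K(z)$ have degree $d\ge2$. A \emph{lift} of $\varphi$ is a pair $(F,G)$ of binary forms of degree $d$ with $\varphi(X/Y)=F(X,Y)/G(X,Y)$. The height $h(\varphi)$ is the height of the point of $\PP^{2d+1}$ given by the coefficients of a lift. The canonical height $\hh_\varphi(P)=\lim d^{-n}h(\varphi^n(P))$ is nonnegative, is compatible with conjugation, and satisfies $\hh_\varphi\circ\varphi=d\hh_\varphi$. By \cite[Theorem 3.1]{CallSilverman}, applied to the family of all maps of degree $d$,
\begin{equation}\label{eqn:CS}|\hh_\varphi(P)-h(P)|\le c_1\max\{1,h(\varphi)\}\qquad\text{for all }P\in\PP^1(\overline{\QQ}).\end{equation}

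Let $|F,G|_v$ be the largest absolute value of a coefficient of $F$ or $G$, and put
\[\rho_v(\varphi)=2d\log|F,G|_v-\log|\Res(F,G)|_v.\]
This is independent of the lift. For finite $v$, it is nonnegative, it is invariant under conjugation by $\GL_2(\mathcal{O}_v)$, and it vanishes exactly when $\varphi$ has good reduction at $v$. For archimedean $v$, the Sylvester determinant gives $\rho_v(\varphi)\ge-\log((2d)!)$. As $\sum_vr_v\rho_v(\varphi)=2d\,h(\varphi)$, we obtain
\begin{equation}\label{eqn:resheight}\sum_{v\in M_K^0}r_v\rho_v(\varphi)\le c_2\max\{1,h(\varphi)\}.\end{equation}
For a finite set $S$ of places containing the archimedean ones, let
\[R_S(\varphi)=\sum_{v\notin S}r_v\rho_v(\varphi),\qquad\mu_S(\varphi)=R_S(\varphi)-\min_{f\in\PGL_2(K)}R_S(f\varphi f^{-1}).\]
When $K=\QQ$ and $S=\{\infty\}$, we have $R_S(\varphi)=\log|\Res(\varphi)|$.

\begin{definition*}
A map $\psi\in K(z)$ is \emph{reduced} if it has the least height among its $\PGL_2(K)$-conjugates. Every $\varphi$ has a reduced conjugate $\psi$ by Northcott's theorem, and we set
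\[H(\varphi)=\max\{1,h(\psi)\}.\]
We write $\Sigma(\varphi)$ for the set consisting of the archimedean places and the finite places at which no $\PGL_2(K)$-conjugate of $\varphi$ has good reduction.
\end{definition*}

Both $H(\varphi)$ and $\Sigma(\varphi)$ depend only on the $\PGL_2(K)$-conjugacy class of $\varphi$.

A point is \emph{exceptional} for $\varphi$ if its backward orbit is finite. The point $\infty$ is exceptional exactly when $\varphi^2$ is a polynomial \cite[Theorems 1.6 and 1.7]{Silverman:ADS}. We need the following consequence of a quantitative form of Roth's theorem.

\begin{thm}[Hsia--Silverman {\cite[Theorem 11]{HsiaSilverman}}]\label{thm:HS}
Let $d\ge2$, $D\ge1$ and $0<\epsilon\le1$. There is a $\gamma=\gamma(d,D,\epsilon)$ such that the following holds. Let $[K:\QQ]\le D$, let $S$ be a set of $s$ places of $K$, and let $\psi\in K(z)$ have degree $d$. Let $A\in\PP^1(K)$ be non-exceptional and let $P\in\PP^1(K)$ have infinite orbit. Then the number of $n\ge0$ with
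\[\sum_{v\in S}r_v\lambda_v(\psi^n(P),A)\ge\epsilon\,\hh_\psi(\psi^n(P))\]
is at most
\[4^s\gamma+\log_d^+\left(\frac{\max\{1,h(\psi)\}+\hh_\psi(A)}{\hh_\psi(P)}\right).\]
\end{thm}

\section{Changes of coordinate}\label{section:coordinates}

The goal of this section is the following unconditional bound. It involves the height of a reduced conjugate of $\varphi$ rather than that of $\varphi$.

\begin{thm}\label{thm:reduction}
Let $d\ge2$, $D\ge1$ and $0<\epsilon\le1$. There is a $B_1=B_1(d,D,\epsilon)$ such that if $K,S,\varphi$ are as in Theorem \ref{thm:general} and $\alpha\in\PP^1(K)$ has infinite orbit, then this orbit contains at most
\[4^sB_1+\log_d^+\left(\frac{H(\varphi)+\mu_S(\varphi)}{\hh_\varphi(\alpha)}\right)\]
points $x\in K$ satisfying \eqref{eqn:quasi}.
\end{thm}

Let $v\in M_K^0$, and let $f\in\PGL_2(K)$ be given by a matrix $U$ whose largest entry has absolute value $|U|_v$. Put
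\[\tau_v(f)=2\log|U|_v-\log|\det U|_v\ge0.\]
Passing to the adjugate matrix shows that $\tau_v(f^{-1})=\tau_v(f)$. Since $\|U\mathbf{x}\|_v\le|U|_v\|\mathbf{x}\|_v$ and $U\mathbf{x}\wedge U\mathbf{y}=(\det U)\,\mathbf{x}\wedge\mathbf{y}$, it follows that for $P\ne Q$,
\begin{equation}\label{eqn:distortion}|\lambda_v(f(P),f(Q))-\lambda_v(P,Q)|\le\tau_v(f).\end{equation}
The next lemma bounds $\tau_v$ by resultants. It is close to estimates of Bruin and Molnar \cite{BruinMolnar} and of Rumely \cite{Rumely}.

\begin{lem}\label{lem:distortion}
Let $\psi\in K(z)$ have degree $d\ge2$, let $f\in\PGL_2(K)$, and let $\varphi=f\psi f^{-1}$. Then for every $v\in M_K^0$,
\[\tau_v(f)\le\rho_v(\varphi)+2\rho_v(\psi).\]
\end{lem}

\begin{proof}
We work over $K_v$. By the elementary divisor theorem, after conjugating $\varphi$ and $\psi$ by elements of $\GL_2(\mathcal{O}_v)$ we may assume that $f(z)=az$ with $|a|_v\le1$. Then $\tau:=\tau_v(f)=-\log|a|_v$. Choose a lift $(F,G)$ of $\psi$ with $|F,G|_v=1$. The nonzero entries in the first column of the Sylvester matrix are among the coefficients $F(1,0)$ and $G(1,0)$ of $X^d$, so
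\[\max\{|F(1,0)|_v,|G(1,0)|_v\}\ge|\Res(F,G)|_v=\exp(-\rho_v(\psi)).\]
The pair $(aF(X,aY),G(X,aY))$ is a lift of $\varphi$. Its resultant is $a^{d^2+d}\Res(F,G)$, and its coefficients include $aF(1,0)$ and $G(1,0)$. Therefore
\[\rho_v(\varphi)\ge-2d\bigl(\tau+\rho_v(\psi)\bigr)+(d^2+d)\tau+\rho_v(\psi)=(d^2-d)\tau-(2d-1)\rho_v(\psi).\]
The lemma follows because $d^2-d\ge1$ and $2d-1\le2(d^2-d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Write $\varphi=f\psi f^{-1}$ with $\psi$ reduced and $f\in\PGL_2(K)$. Put
\[H=H(\varphi),\qquad A=f^{-1}(\infty),\qquad Q_n=f^{-1}(\varphi^n(\alpha)),\qquad\hh_n=\hh_\psi(Q_n)=d^n\hh_\varphi(\alpha),\]
and let $W=\mu_S(\varphi)+(c_1+3c_2)H$. The point $A$ is not exceptional for $\psi$, the $Q_n$ are distinct, and $\hh_n>0$. Let $J$ be the set of $n\ge0$ for which $\varphi^n(\alpha)$ lies in $K$ and satisfies \eqref{eqn:quasi}. We may assume that $\#J>s$.

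By definition, $R_S(\varphi)\le\mu_S(\varphi)+R_S(\psi)$. Lemma \ref{lem:distortion} and \eqref{eqn:resheight} therefore give
\[\sum_{v\notin S}r_v\tau_v(f)\le\mu_S(\varphi)+3R_S(\psi)\le\mu_S(\varphi)+3c_2H.\]
For $n\in J$, it then follows from \eqref{eqn:distortion} and \eqref{eqn:quasi} that
\[\sum_{v\notin S}r_v\lambda_v(Q_n,A)\le(1-\epsilon)\hh_n+\mu_S(\varphi)+3c_2H.\]
Subtracting this from the first inequality of \eqref{eqn:liouville} and using \eqref{eqn:CS}, we find
\begin{equation}\label{eqn:proximity}\sum_{v\in S}r_v\lambda_v(Q_n,A)\ge\epsilon\hh_n+h(A)-W\qquad(n\in J).\end{equation}

We first use \eqref{eqn:proximity} to bound the height of $A$. For each $n\in J$ there is a $v\in S$ with $r_v\lambda_v(Q_n,A)\ge(h(A)-W)/s$. Let $n_0$ be the $(s+1)$-st smallest element of $J$. Then the same place $v$ serves for two indices $m<n\le n_0$. The triangle inequality for $\delta_v$, followed by \eqref{eqn:liouville} and \eqref{eqn:CS}, yields
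\[\frac{h(A)-W}{s}-\log2\le r_v\lambda_v(Q_m,Q_n)\le2\hh_{n_0}+2c_1H+\log2.\]
As $c_1H+\log2\le W$, we get $h(A)\le W+2s(\hh_{n_0}+W)$. Using \eqref{eqn:CS} once more,
\begin{equation}\label{eqn:heightA}H+\hh_\psi(A)\le(2s+3)W+2s\hh_{n_0}.\end{equation}

Now let $n_1$ be the least integer $n\ge n_0$ with $\epsilon\hh_n\ge2W$. By \eqref{eqn:heightA}, we have $H+\hh_\psi(A)\le5s\hh_{n_1}$. For $n\in J$ with $n\ge n_1$, the right-hand side of \eqref{eqn:proximity} is at least $\epsilon\hh_n/2$. Theorem \ref{thm:HS}, applied to $\psi$, $A$ and $P=Q_{n_1}$, shows that
\[\#\{n\in J:n\ge n_1\}\le4^s\gamma(d,D,\epsilon/2)+\log_d(5s).\]

It remains to count the elements of $J$ below $n_1$. If $n_1=n_0$, there are $s$ of them. Otherwise $\epsilon d^{n_1-1}\hh_\varphi(\alpha)<2W$, and there are at most
\[n_1\le1+\log_d\left(\frac{2(c_1+3c_2)}{\epsilon}\right)+\log_d^+\left(\frac{H+\mu_S(\varphi)}{\hh_\varphi(\alpha)}\right)\]
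of them. Adding the two counts proves the theorem.
\end{proof}

\section{Cross-ratios of small points}\label{section:crossratios}

In this section we show that a long orbit of small points produces many numbers $z$ of large height for which $z$ and $1-z$ are nearly units outside $\Sigma(\psi)$. No conjecture is used.

Throughout the section, $\psi\in K(z)$ is reduced of degree $d$, and we write $H=H(\psi)$ and $\Sigma=\Sigma(\psi)$. For each $v\notin\Sigma$, choose $f_v\in\PGL_2(K)$ such that $\psi_v=f_v\psi f_v^{-1}$ has good reduction at $v$, taking $f_v$ to be the identity whenever possible. By Lemma \ref{lem:distortion} and \eqref{eqn:resheight},
\begin{equation}\label{eqn:localmodels}\sum_{v\notin\Sigma}r_v\tau_v(f_v)\le2c_2H.\end{equation}
For distinct $P,Q\in\PP^1(K)$ and $v\notin\Sigma$, put
\[\lambda_v^*(P,Q)=\lambda_v(f_v(P),f_v(Q)),\qquad\Lambda(P,Q)=\sum_{v\notin\Sigma}r_v\lambda_v^*(P,Q)\ge0.\]
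Thus $\Lambda(P,Q)$ measures the congruences between $P$ and $Q$ at the good places. The first proposition says that small points have few such congruences. It is a global variant of Baker's inequality for dynamical Green's functions \cite{Baker}; what matters here is that the bound is linear in $H$.

\begin{prop}\label{prop:collisions}
There is a constant $c_3$ such that the following holds. Let $k\ge1$, $m=d^k$ and $N=m^2$. If $P_1,\dots,P_N\in\PP^1(K)$ are distinct and $\hh_\psi(\psi^k(P_i))\le H$ for all $i$, then
\[\binom N2^{-1}\sum_{i<j}\Lambda(P_i,P_j)\le\frac{c_3H}{m}.\]
\end{prop}

\begin{proof}
Let $\mathbf{x}_i=(x_i,x_i')$ and $\mathbf{y}_i=(y_i,y_i')$ be lifts of $P_i$ and $\psi^k(P_i)$ to $K^2$. Form the $N\times N$ determinant
\[E=\det\Bigl(x_i^a(x_i')^{m-1-a}\,y_i^b(y_i')^{m-1-b}\Bigr),\]
with rows indexed by $i$ and columns by the pairs $0\le a,b<m$. The quantity
\[E_v=\frac{|E|_v}{\prod_{i=1}^N(\|\mathbf{x}_i\|_v\|\mathbf{y}_i\|_v)^{m-1}}\]
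does not depend on the lifts. We have $E_v\le1$ for all $v$, by the ultrametric inequality at finite places and by Hadamard's inequality at archimedean ones.

Let $(F,G)$ be a lift of $\psi^k$, and take $\mathbf{y}_i=(F(\mathbf{x}_i),G(\mathbf{x}_i))$. The $i$-th row then consists of the values at $\mathbf{x}_i$ of the $N$ forms
\[X^aY^{m-1-a}F^bG^{m-1-b},\qquad0\le a,b<m,\]
each of degree $m^2-1=N-1$. If $\Theta$ is the determinant of their coefficient matrix in the monomial basis, the Vandermonde identity gives
\begin{equation}\label{eqn:vandermonde}E=\pm\,\Theta\prod_{i<j}\mathbf{x}_i\wedge\mathbf{x}_j.\end{equation}
Since $1,z,\dots,z^{m-1}$ is a basis of $K(z)$ over $K(\psi^k(z))$, the functions $z^a\psi^k(z)^b$ are linearly independent over $K$. Hence $\Theta\ne0$ and $E\ne0$. The product formula, \eqref{eqn:normheight} and \eqref{eqn:CS} now give
\begin{equation}\label{eqn:globalE}
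\begin{split}
-\sum_{v\in M_K}r_v\log E_v&\le(m-1)\sum_{i=1}^N\bigl(h(P_i)+h(\psi^k(P_i))+\log2\bigr)\\
&\le N(m-1)(2c_1+3)H.
\end{split}
\end{equation}

Let $v\notin\Sigma$, and let $E_v'$ be defined like $E_v$, but for the map $\psi_v$ and the points $f_v(P_i)$. By good reduction, $\psi_v^k$ has a lift with $v$-integral coefficients which sends vectors of norm $1$ to vectors of norm $1$. Use this lift, and lifts of norm $1$ of the points $f_v(P_i)$, in \eqref{eqn:vandermonde}. The corresponding $\Theta$ is $v$-integral, so
\[-\log E_v'\ge\sum_{i<j}\lambda_v^*(P_i,P_j).\]
We may also compute $E_v'$ from the lifts $U\mathbf{x}_i$ and $U\mathbf{y}_i$, where $U$ is a matrix of $f_v$. This substitution multiplies $E$ by
\[\det(\Sym^{m-1}U\otimes\Sym^{m-1}U)=(\det U)^{N(m-1)},\]
and it multiplies the denominator of $E_v$ by at most $|U|_v^{2N(m-1)}$. Consequently,
\[-\log E_v\ge-\log E_v'-N(m-1)\tau_v(f_v)\ge\sum_{i<j}\lambda_v^*(P_i,P_j)-N(m-1)\tau_v(f_v).\]
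Sum this over $v\notin\Sigma$ with weights $r_v$, and use $-\log E_v\ge0$ for $v\in\Sigma$. By \eqref{eqn:localmodels} and \eqref{eqn:globalE},
\[\sum_{i<j}\Lambda(P_i,P_j)\le N(m-1)(2c_1+2c_2+3)H.\]
Since $\binom N2=N(m-1)(m+1)/2$, we may take $c_3=2(2c_1+2c_2+3)$.
\end{proof}

The next lemma shows that an orbit cannot have small Weil height in any coordinate. It is here that we use the assumption that $\psi$ is reduced. Set
\[\kappa=\frac1{2(d+1)(2d+1)},\qquad H_0=2\log\bigl((2d+1)!\bigr).\]

\begin{lem}\label{lem:interpolation}
Suppose that $H\ge H_0$. Let $P\in\PP^1(K)$ be such that $P,\psi(P),\dots,\psi^{2d}(P)$ are distinct. Then for every $g\in\PGL_2(K)$ there is an $i$ with $0\le i\le2d+1$ and $h(g(\psi^i(P)))\ge\kappa H$.
\end{lem}

\begin{proof}
Let $\mathbf{x}_i$ be a lift of $z_i=g(\psi^i(P))$, and let $(F,G)$ be a lift of $g\psi g^{-1}$. Consider the $2d+1$ linear equations
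\[(F_1(\mathbf{x}_i),G_1(\mathbf{x}_i))\wedge\mathbf{x}_{i+1}=0,\qquad0\le i\le2d,\]
in the $2d+2$ coefficients of a pair $(F_1,G_1)$ of forms of degree $d$. The pair $(F,G)$ is a solution. For any solution, the form $FG_1-F_1G$ of degree $2d$ vanishes at $2d+1$ distinct points of $\PP^1$, and so is zero. As $F$ and $G$ are coprime, $(F_1,G_1)$ is a scalar multiple of $(F,G)$.

The system thus has rank $2d+1$, and the coefficients of $(F,G)$ are proportional to its signed maximal minors. Expanding these minors gives
\[h(g\psi g^{-1})\le\sum_{i=0}^{2d}\bigl(d\,h(z_i)+h(z_{i+1})\bigr)+\log\bigl((2d+1)!\bigr)\le\frac1{2\kappa}\max_ih(z_i)+\frac H2.\]
Since $\psi$ is reduced and $H>1$, the left-hand side is at least $h(\psi)=H$.
\end{proof}

\begin{definition*}
A \emph{small segment of length $M$} for a map $\varphi\in K(z)$ is a sequence $P,\varphi(P),\dots,\varphi^M(P)$ of distinct points of $\PP^1(K)$ with $\hh_\varphi(\varphi^M(P))\le H(\varphi)$.
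\end{definition*}

This notion is invariant under $\PGL_2(K)$-conjugation, and an initial part of a small segment is again a small segment. For $z\in K\setminus\{0,1\}$, put
\[\nu(z)=\sum_{v\notin\Sigma}r_v\Bigl(\bigl|\log|z|_v\bigr|+\bigl|\log|1-z|_v\bigr|\Bigr).\]

\begin{prop}\label{prop:crossratios}
There is a constant $c_4$, and for each $\eta>0$ a constant $C_1=C_1(d,\eta)$, such that the following holds for all $n\ge1$. If $H\ge H_0$ and $\psi$ has a small segment of length at least $C_1n$, then there is a set $Z\subseteq K\setminus\{0,1\}$ of $n$ elements with
\[\kappa H\le h(z)\le c_4H\qquad\text{and}\qquad\nu(z)\le\eta H\qquad\text{for all }z\in Z.\]
\end{prop}

\begin{proof}
Let $k\ge1$ be the least integer for which $m=d^k$ and $N=m^2$ satisfy
\begin{equation}\label{eqn:choicek}m\ge\frac{48(d+1)c_3}{\eta},\qquad N\ge(4d+4)(n+1).\end{equation}
Then $N+k\le C_1n$ for a suitable $C_1(d,\eta)$. Let $P_1,\dots,P_N$ be the first $N$ points of the small segment. They satisfy the hypotheses of Proposition \ref{prop:collisions}. Let $\mathbf{x}_i$ be a lift of $P_i$, and abbreviate $[ij]=\mathbf{x}_i\wedge\mathbf{x}_j$.

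Given distinct indices $a,b,c$, let $g\in\PGL_2(K)$ send $P_a,P_b,P_c$ to $0,1,\infty$, and put $z_i=g(P_i)$. For $i\notin\{a,b,c\}$ we have
\[z_i=\frac{[ia][bc]}{[ic][ba]},\qquad1-z_i=\frac{[ib][ac]}{[ic][ab]}.\]
The first formula and \eqref{eqn:CS} give
\[h(z_i)\le h(P_a)+h(P_b)+h(P_c)+h(P_i)+\log4\le c_4H,\]
with $c_4=4c_1+6$. Cross-ratios are unchanged by $f_v$, so for $v\notin\Sigma$,
\[\log|z_i|_v=\lambda_v^*(P_i,P_c)+\lambda_v^*(P_b,P_a)-\lambda_v^*(P_i,P_a)-\lambda_v^*(P_b,P_c),\]
and similarly for $1-z_i$. Hence $\nu(z_i)$ is at most twice the sum of $\Lambda$ over the six pairs formed from $P_a,P_b,P_c,P_i$. Averaging over $(a,b,c)$ and applying Proposition \ref{prop:collisions}, we find a triple for which
\[\sum_{i\notin\{a,b,c\}}\nu(z_i)\le\frac{12c_3NH}{m}.\]
Fix this triple. By \eqref{eqn:choicek}, at most $N/(4d+4)$ indices $i\notin\{a,b,c\}$ have $\nu(z_i)>\eta H$.

On the other hand, Lemma \ref{lem:interpolation} shows that every block of $2d+2$ consecutive indices contains an $i$ with $h(z_i)\ge\kappa H$. Such an $i$ is not in $\{a,b,c\}$, because $0,1,\infty$ have height zero. The number of indices satisfying all the required inequalities is therefore at least
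\[\frac N{2d+2}-1-\frac N{4d+4}\ge n.\]
As the $z_i$ are distinct, this proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:unconditional}}\label{section:proof}

In view of Theorem \ref{thm:reduction}, it remains to bound the length of a small segment.

\begin{prop}\label{prop:segments}
Let $d\ge2$ and $D\ge1$. Let $[K:\QQ]\le D$, and let $\varphi\in K(z)$ have degree $d$.
\begin{enumerate}
\item[(a)] If the joint $abc$-conjecture holds for $D$, then the length of a small segment for $\varphi$ is bounded in terms of $d$ and $D$.
\item[(b)] Unconditionally, this length is at most $C_2^{\#\Sigma(\varphi)}$, where $C_2=C_2(d,D)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may replace $\varphi$ by a reduced conjugate $\psi$ and use the notation of \S\ref{section:crossratios}. By \eqref{eqn:CS}, the points of a small segment have height at most $(c_1+1)H$, and they have degree at most $D$. Northcott's theorem therefore bounds the length in terms of $d$, $D$ and $H$. In each part, it thus suffices to show that a segment longer than a bound of the stated form forces $H$ to be bounded in terms of $d$ and $D$. We may assume that $H\ge H_0$.

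(a) Put $\eta=\kappa/(4D)$, and fix an integer $r$ with
\begin{equation}\label{eqn:choicer}\frac{r\kappa}4\ge Dc_2+3D^2c_4+1.\end{equation}
Let $\Phi$ and $C_0$ be given by Conjecture \ref{conj:joint} for $D$, $r$ and $\epsilon=1/2$, and let $n=1+\deg\Phi$. These choices depend only on $d$ and $D$. Suppose there is a small segment of length at least $C_1(d,\eta)n$, and let $Z$ be as in Proposition \ref{prop:crossratios}. Since $\#Z>\deg\Phi$, there is a $\mathbf{z}=(z_1,\dots,z_r)\in Z^r$ with $\Phi(\mathbf{z})\ne0$.

The field $L=\QQ(\mathbf{z})\subseteq K$ is generated by at most $D$ of the $z_j$. It is thus the field of definition of a projective point of height at most $Dc_4H$, and \eqref{eqn:disc} gives
\[\Delta(\mathbf{z})\le3D^2c_4H.\]

Let $V$ be the set of finite places of $K$ at which some $z_j$ or $1-z_j$ has nonzero valuation. If $v\in V\cap\Sigma$, then $\rho_v(\psi)>0$, and so $r_v\rho_v(\psi)\ge N_v$. If $v\in V\setminus\Sigma$, then $v$ contributes at least $N_v$ to some $\nu(z_j)$. Every prime of $L$ counted by $\rad(\mathbf{z})$ lies below a place of $V$, whose residue field is at least as large. Hence, by \eqref{eqn:resheight},
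\[\rad(\mathbf{z})\le D\sum_{v\in V}N_v\le D(c_2+r\eta)H=\Bigl(Dc_2+\frac{r\kappa}4\Bigr)H.\]
Conjecture \ref{conj:joint} now gives
\[\frac{r\kappa}2H\le\frac12\sum_{j=1}^rh(z_j)\le\Bigl(Dc_2+\frac{r\kappa}4+3D^2c_4\Bigr)H+C_0,\]
and so $H\le C_0$ by \eqref{eqn:choicer}.

(b) We use the standard gap principle for the unit equation (cf.~\cite{BeukersSchlickewei}). Put $\eta=\kappa/4$ and $\sigma=\#\Sigma\ge1$, and let $n$ be the least integer exceeding $(1+12c_4/\eta)^{2\sigma}$. Suppose there is a small segment of length at least $C_1(d,\eta)n$, and let $Z$ be as in Proposition \ref{prop:crossratios}. For $z\in Z$, the vector
\[\ell(z)=\bigl(r_v\log|z|_v,\ r_v\log|1-z|_v\bigr)_{v\in\Sigma}\in\RR^{2\sigma}\]
satisfies $\|\ell(z)\|_1\le2h(z)+2h(1-z)\le6c_4H$. By a comparison of volumes, the open $\ell^1$-balls of radius $\eta H/2$ about these $n$ vectors cannot be pairwise disjoint. So there are $z\ne z'$ in $Z$ with $\|\ell(z)-\ell(z')\|_1\le\eta H$.

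Let $u=z/z'$ and $w=(1-z)/(1-z')$. Since $2h(x)=\sum_vr_v\bigl|\log|x|_v\bigr|$ for $x\in K^*$,
\[2h(u)+2h(w)\le\eta H+\nu(z)+\nu(z')\le3\eta H.\]
We have $(u-w)z'=1-w$. If $u=w$, this would give $w=1$ and $z=z'$. Thus $z'=(1-w)/(u-w)$, and
\[\kappa H\le h(z')\le h(u)+h(w)+\log2\le\tfrac38\kappa H+\log2.\]
It follows that $H\le2/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:general} and \ref{thm:unconditional}]
Let $M$ be a positive integer such that $\varphi$ has no small segment of length $M$. If $\alpha$ has finite orbit, then $\hh_\varphi$ vanishes on this orbit, which therefore has at most $M$ points. If $\alpha$ has infinite orbit, then $d^M\hh_\varphi(\alpha)>H(\varphi)\ge1$. Theorem \ref{thm:reduction} then bounds the number of points of the orbit satisfying \eqref{eqn:quasi} by
\[4^sB_1+M+\log_d\bigl(1+\mu_S(\varphi)\bigr).\]
Under the joint $abc$-conjecture for $D$, Proposition \ref{prop:segments}(a) lets us choose $M$ in terms of $d$ and $D$ alone, which proves Theorem \ref{thm:general}. Since $\#\Sigma(\varphi)\le s+t$, Proposition \ref{prop:segments}(b) lets us choose $M\le C_2^{s+t}+1$ unconditionally, which proves Theorem \ref{thm:unconditional}.
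\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We recall from \cite{BruinMolnar} why an affine minimal map $\varphi\in\QQ(z)$ is minimal among all its $\QQ$-conjugates. As $\SL_2(\ZZ)$ acts transitively on $\PP^1(\QQ)$, every $f\in\PGL_2(\QQ)$ can be written as $f=g\circ f_0$, with $g\in\SL_2(\ZZ)$ and $f_0$ affine. Then
\[|\Res(f\varphi f^{-1})|=|\Res(f_0\varphi f_0^{-1})|\ge|\Res(\varphi)|.\]
Hence $\mu_{\{\infty\}}(\varphi)=0$. The result is now the case $D=1$, $S=\{\infty\}$, $\epsilon=1$ of Theorem \ref{thm:general}.
\end{proof}

\begin{rmk}
The rescaling mentioned in the introduction shows that the dependence on $\mu_S$ is sharp. Fix $\varphi\in\QQ(z)$ with $\varphi^2\notin\QQ[z]$, and fix $\alpha\in\QQ$ whose orbit is infinite and avoids $\infty$. Let $b_n$ be the product of the denominators of the first $n$ points of the orbit, so that $\log b_n=O(d^n)$. The resultant of $\varphi_n(z)=b_n\varphi(z/b_n)$ divides $b_n^{d^2+d}\Res(\varphi)$, and so $\mu_{\{\infty\}}(\varphi_n)=O(d^n)$. The orbit of $b_n\alpha$ under $\varphi_n$ contains at least
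\[n\ge\log_d\bigl(1+\mu_{\{\infty\}}(\varphi_n)\bigr)-O(1)\]
integers. Thus the logarithmic term in Theorem \ref{thm:general} cannot be multiplied by any constant less than $1$.
\end{rmk}

\end{document}
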